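\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sA}{\mathbb{A}}
\newcommand{\sB}{\mathbb{B}}
\newcommand{\sG}{\mathbb{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Cos}{\mathsf{Cos}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Clo}{\operatorname{Clo}}
\newcommand{\Hp}{\operatorname{Hp}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\sem}[1]{[\![#1]\!]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Solvable groups and finite Mal'cev relations]{Solvable Groups and Finite
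Mal'cev Relations:\\ primes, props, and constraint satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fong and Zanasi construct categories of relations as pushouts of spans and
cospans. For a variety of algebras, their hypothesis amounts to a Mal'cev
operation, and their model example is linear algebra. We determine how far
finite Mal'cev relations can be from linear ones. For a nonempty set $\pi$ of
primes, we prove that a finite relational structure is a retract of a structure
of cosets in a finite \emph{solvable} $\pi$-group if and only if it is preserved
by a Mal'cev operation and, for each finite simple $\pi'$-group $\Gamma$, by an
idempotent $\Gamma$-symmetric operation. In particular, cosets in solvable groups
account for all finite Mal'cev structures, including those that come from
non-solvable groups. Solvable groups are therefore complete for the string
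diagram equations of finite Mal'cev algebras, and every Mal'cev constraint
satisfaction problem is a subgroup problem over a solvable group. We also show
that no bound on the Fitting length suffices.
\end{abstract}

\maketitle

\section{Introduction}

Many calculi of string diagrams interpret a network as a relation between the
values on its boundary wires. The best understood case is that of linear
relations over a field $\mathsf{k}$. Their prop $\mathsf{SV}_{\mathsf k}$ is the
pushout
\begin{equation}\label{eq:linear}
\vcenter{\xymatrix@R=18pt{
\Vect_{\mathsf k}+\Vect_{\mathsf k}^{op} \ar[r]\ar[d] &
\mathsf{Span}(\Vect_{\mathsf k}) \ar[d]\\
\mathsf{Cospan}(\Vect_{\mathsf k}) \ar[r] & \mathsf{SV}_{\mathsf k}
}}
\end{equation}
and this description leads to a complete axiomatisation \cite{BSZ}. Fong and
Zanasi \cite{FZ} isolated a hypothesis under which a category of relations is
such a pushout, and began to apply it to categories of algebras. For a variety,
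with its surjections, the hypothesis says that there is a \emph{Mal'cev} term:
\begin{equation}\label{eq:malcev}
m(x,y,y)=x=m(y,y,x).
\end{equation}
Groups, rings, quasigroups and Heyting algebras all have one.

This raises the question of what the class contains. Is a Mal'cev theory of
relations assembled from linear algebra, or does it need other building blocks?
There is reason to expect others. The class includes the cosets in every
nonabelian simple group, as well as algebras whose congruences have blocks of
unequal sizes. The same gap appears in constraint satisfaction. Feder and Vardi
\cite{FV} solved the problems whose constraints are cosets in a finite group,
Feder \cite{Fed} treated near subgroups, and the general Mal'cev case required a
new algorithm \cite{BD}.

We show that in the finite case no other building blocks are needed. Our main
theorem
\begin{itemize}
\item presents every finite Mal'cev structure as a retract of a structure of
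cosets in a solvable group, that is, in an iterated extension of vector spaces
over prime fields;
\item says exactly which sets of primes suffice, in terms of the symmetric
operations that the structure admits;
\item is sharp, in that the number of nilpotent layers cannot be bounded.
\end{itemize}
For props, it takes the following form. Whenever $\cP$ is a prop of relations on
a finite set, all of them difunctional, there are a finite solvable group $G$ and
a diagram
\[
\xymatrix@C=36pt{\Cos(G) & \ \cQ\  \ar@{_{(}->}[l] \ar@{->>}[r] & \cP,}
\]
where $\Cos(G)$ is the prop of cosets in powers of $G$. This resembles the prime
decomposition of finite semigroups \cite{KR}, but here the nonabelian simple
groups do not occur as factors. To our knowledge the result is new even when
$\cP$ is the prop of cosets in a non-solvable group.

The closest earlier idea comes from topology. Sipacheva \cite{Sip} proved that a
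compact space with a continuous Mal'cev operation is a retract of a topological
group, and Cauty \cite{Cau} showed that the group cannot always be compact. Our
retraction is defined on words, as in that line of work; the difficulty is to make
it factor through a finite solvable group. For finite structures, Bodirsky and
Moorhead \cite{BM} give a family from which all \emph{conservative} Mal'cev
structures can be constructed. Lichter and Pago \cite{LP} give a coset version of
one particular Mal'cev counterexample. Bodirsky and Wei\ss\ \cite{BW} show that
being a coset structure cannot be expressed by linear identities; we show that
being a retract of one can, for each set of primes. Symmetry conditions indexed
by simple groups appear in the work of Meyer and Starke \cite{MS}.

\subsection*{Synopsis}
Section~\ref{sec:relations} introduces Mal'cev structures, cosets and their props.
Section~\ref{sec:main} states the main result (Theorem~\ref{thm:main}), its form
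for props (Theorem~\ref{thm:props}), and the lower bound
(Theorem~\ref{thm:fitting}). Section~\ref{sec:examples} gives examples, and
Section~\ref{sec:conclusion} lists what remains open. Appendix~\ref{app:main}
contains the construction behind Theorem~\ref{thm:main}, and
Appendix~\ref{app:fitting} proves Theorem~\ref{thm:fitting}.

\subsection*{Conventions}
Structures and algebras are nonempty. For a set $\pi$ of primes, a $\pi$-number
has all its prime factors in $\pi$, a $\pi$-group is a finite group whose order is
a $\pi$-number, and $\pi'$ is the complement of $\pi$. We write $R\,;S$ for the
composite of relations and $R^\circ$ for the converse. Maps act on tuples and
words letter by letter.

\section{Relations and cosets}\label{sec:relations}

We first record the link with \cite{FZ}. It is a case of a known description of
exact Mal'cev categories \cite{CKP}.

\begin{prop}
A variety of algebras, with surjections as the distinguished subcategory,
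satisfies Assumption~2 of \cite{FZ} if and only if it has a Mal'cev term.
\end{prop}
\begin{proof}
The only clause that can fail requires the apex of a span of surjections to map
onto the pullback of its pushout. For congruences $\alpha,\beta$ on $X$, the map
$X\to X/\alpha\times_{X/(\alpha\vee\beta)}X/\beta$ is onto exactly when
$\alpha\,;\beta=\alpha\vee\beta$. So the clause says that congruences permute,
and Mal'cev's theorem applies.
\end{proof}

\begin{defn}
A {\bf structure} $\sA$ is a set $A$ with a family, possibly infinite, of finitary
relations. A {\bf polymorphism} is an operation on $A$ preserving them all. We call
$\sA$ a {\bf Mal'cev structure} if some polymorphism satisfies \eqref{eq:malcev}.
It is a {\bf retract} of a structure $\sB$ of the same signature if there are
homomorphisms $\iota\colon\sA\to\sB$ and $r\colon\sB\to\sA$ with
$r\iota=\mathit{id}$.
\end{defn}

\begin{defn}
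A {\bf coset structure} over a group $G$ has domain $G$, and each of its relations
is empty or is a coset of a subgroup of a power of $G$. Every {\bf heap word}
$x_{i_1}x_{i_2}^{-1}x_{i_3}\cdots x_{i_{2j}}^{-1}x_{i_{2j+1}}$ defines an
idempotent polymorphism of it.
\end{defn}

\begin{defn}
For a finite group $\Gamma$, an operation $f\colon A^\Gamma\to A$ is
{\bf $\Gamma$-symmetric} if
$f((x_{\gamma\delta})_{\delta\in\Gamma})=f((x_\delta)_{\delta\in\Gamma})$ for all
$\gamma\in\Gamma$. For $\Gamma=\Z/p$ this is a {\bf cyclic} operation of arity $p$.
\end{defn}

A {\bf diagram} over a signature is built, by composition and monoidal product,
from the relation symbols, identities, symmetries, and four structural
generators: copy, discard and their converses. In a structure $\sA$ a diagram $d$
denotes a relation $\sem{d}_\sA$. It is the relation defined by a primitive
positive formula, that is, an existentially quantified conjunction of atomic
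formulas.

\begin{lem}\label{lem:retract}
Let $\sA$ be a retract of $\sB$. Then $\sem{d}_\sA=r(\sem{d}_\sB)$ for every
diagram $d$. Moreover $f\mapsto r\circ f\circ\iota$ sends polymorphisms of $\sB$
to polymorphisms of $\sA$, and preserves idempotence, \eqref{eq:malcev} and
$\Gamma$-symmetry.
\end{lem}
\begin{proof}
Homomorphisms preserve primitive positive formulas, so
$\sem{d}_\sA=r\iota\sem{d}_\sA\subseteq r\sem{d}_\sB\subseteq\sem{d}_\sA$. The
second claim follows by substitution.
\end{proof}

\begin{defn}
A {\bf relational prop} on $A$ is a prop whose arrows $n\to k$ are some of the
relations between $A^n$ and $A^k$, with relational composition and cartesian
product, and which contains the four structural generators. For a finite group
$G$, the cosets and the empty relations form a relational prop $\Cos(G)$.
\end{defn}

A relation $R$ is {\bf difunctional} if $R\,;R^\circ;R=R$. The next fact is
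standard.

\begin{prop}\label{prop:difunctional}
Every arrow of a relational prop $\cP$ on a finite set $A$ is difunctional if and
only if the arrows have a common Mal'cev polymorphism.
\end{prop}
\begin{proof}
Relations preserved by a Mal'cev operation are difunctional. Conversely, the value
tables of the ternary polymorphisms form a relation of arity $|A|^3$. It is cut
out by finitely many constraints, so it is an arrow of $\cP$. Hence so is the
relation of all pairs $\big((f(a,b,b))_{a,b},(f(a,a,b))_{a,b}\big)$. The three
projections give pairs $(U_1,V_1)$, $(U_2,V_1)$ and $(U_2,V_3)$ in it. By
difunctionality it contains $(U_1,V_3)$, and a witness $f$ satisfies
\eqref{eq:malcev}.
\end{proof}

\section{Main theorem: a prime decomposition for Mal'cev relations}\label{sec:main}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\pi$ be a nonempty set of primes and $\sA$ a finite structure. The following
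are equivalent.
\begin{enumerate}
\item $\sA$ is a retract of a coset structure over a solvable $\pi$-group.
\item $\sA$ is a retract of a coset structure over a $\pi$-group.
\item $\sA$ is a Mal'cev structure, and has an idempotent $\Gamma$-symmetric
polymorphism for every simple $\pi'$-group $\Gamma$.
\end{enumerate}
\end{thm}

Clearly (1) implies (2).

\begin{proof}[Proof that (2) implies (3)]
By Lemma~\ref{lem:retract} we may assume that $\sA$ is a coset structure over a
$\pi$-group $G$. Then $xy^{-1}z$ is a Mal'cev polymorphism. The functions
$G^\Gamma\to G$ defined by heap words form a coset $H$ of a subgroup $K$ of the
$\pi$-group $G^{G^\Gamma}$. Permuting variables gives an action of $\Gamma$ by
automorphisms that preserves $H$ and $K$. The orders of $K$ and $\Gamma$ are
coprime, so one of them is odd, and that group is solvable \cite{FT}. Glauberman's
lemma \cite[Lemma~3.24]{Isa} states that in such a coprime action, $\Gamma$ fixes
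a point of any transitive $K$-set on which it acts compatibly. A fixed point in
$H$ is the required polymorphism.
\end{proof}

That (3) implies (1) is proved in Appendix~\ref{app:main}. The idea is as follows.
We seek terms $t_l(x_1,\dots,x_l)$ whose value on a word $a_1\cdots a_l$ depends
only on the image of that word in a solvable group. We repair a first guess on one
subquotient of the algebra at a time. Each repair is itself made of terms, and
keeps the value computable by a finite automaton on the whole algebra; this is
what allows the next repair. On an abelian layer we use linear combinations of
words to turn an automaton into a solvable group. On a nonabelian layer, terms are
flexible enough to imitate a prescribed automaton, and we prescribe a solvable one.

When $\pi$ contains every prime, the second half of (3) is vacuous.

\begin{cor}\label{cor:all}
A finite structure is a Mal'cev structure if and only if it is a retract of a
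coset structure over a finite solvable group.
\end{cor}

The odd primes in the decomposition are determined by the structure.

\begin{cor}\label{cor:primes}
Let $\sA$ be a finite Mal'cev structure, and let $\sigma$ be the set of odd primes
$p$ for which $\sA$ has no idempotent cyclic polymorphism of arity $p$. If $\sA$
is a retract of a coset structure over a finite group $G$, then every prime in
$\sigma$ divides $|G|$. Moreover $G$ can be chosen solvable, with no other odd
prime dividing its order.
\end{cor}
\begin{proof}
For the first claim use (2)$\Rightarrow$(3), with $\pi$ the set of all primes
other than $p$. For the second take $\pi=\sigma\cup\{2\}$. A simple $\pi'$-group
has odd order, so it is cyclic of prime order \cite{FT}, and (3) holds.
\end{proof}

\begin{rmk}\label{rmk:size}
A finite idempotent Mal'cev algebra $A$ has cyclic terms of every prime arity
greater than $|A|$ \cite{BK}. So the primes up to $\max(2,|A|)$ always suffice.
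\end{rmk}

\subsection{The case of props}
A {\bf quotient} of a relational prop is its image under a full prop morphism, to
another relational prop, that preserves the structural generators.

\begin{thm}\label{thm:props}
Let $\cP$ be a relational prop on a finite set. Every arrow of $\cP$ is
difunctional if and only if $\cP$ is a quotient of a relational sub-prop of
$\Cos(G)$, for some finite solvable group $G$.
\end{thm}
\begin{proof}
Cosets are difunctional. Converses are defined by the structural generators, so
the equation $R\,;R^\circ;R=R$ passes to quotients. In the other direction, let
$\sA$ have the arrows of $\cP$ as its relations. By
Proposition~\ref{prop:difunctional} and Corollary~\ref{cor:all}, it is a retract
of a coset structure $\sG$ over a solvable group $G$. The relations $\sem{d}_\sG$
form a relational sub-prop $\cQ$ of $\Cos(G)$. By Lemma~\ref{lem:retract}, direct
image under $r$ sends $\sem{d}_\sG$ to $\sem{d}_\sA$, so it is a full morphism
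$\cQ\to\cP$ of the required kind.
\end{proof}

\begin{cor}[Completeness]\label{cor:complete}
An inclusion $\sem{d}\subseteq\sem{d'}$ between diagrams holds in all finite
Mal'cev structures if and only if it holds in all coset structures over finite
solvable groups. It holds for cosets in all $\pi$-groups if and only if it holds
for cosets in all solvable $\pi$-groups.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:retract}, inclusions pass to retracts. Apply
Theorem~\ref{thm:main}.
\end{proof}

Thus an identity of relations, once checked on cosets in finite solvable groups,
holds for the compatible relations of every finite group, ring, quasigroup or
Heyting algebra.

\subsection{Fitting length}
One might hope to go further, and use nilpotent groups or a fixed number of
nilpotent layers. This is impossible.

\begin{thm}\label{thm:fitting}
For every $j\geq1$ there is a finite Mal'cev structure, with finitely many
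relations, that is not a retract of a coset structure over any finite solvable
group of Fitting length less than $j$.
\end{thm}

The proof is in Appendix~\ref{app:fitting}. It uses only a map of polymorphisms
that commutes with substitution of variables, so it also excludes primitive
positive constructions in the sense of \cite{BOP}.

\subsection{Constraint satisfaction}
Write $\CSP(\sA)$ for the class of finite structures that map homomorphically to
$\sA$. A structure and its retracts have the same $\CSP$.

\begin{cor}
For every finite Mal'cev structure $\sA$ there is a coset structure $\sG$ over a
finite solvable group with $\CSP(\sA)=\CSP(\sG)$. Under condition~(3) of
Theorem~\ref{thm:main}, the group can be a $\pi$-group.
\end{cor}

The two problems have the same instances and the same answers. So any algorithm or
logic that handles all coset problems over solvable groups handles all Mal'cev
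problems. Recent algorithmic work on the latter includes \cite{DS,UA}; we do not
use it.

\section{Examples}\label{sec:examples}

\subsection{Linear Relations}
The prop in \eqref{eq:linear}, for a finite field of characteristic $p$, already
consists of cosets in a $p$-group. For $\pi=\{p\}$, Theorem~\ref{thm:main}
characterises by identities the structures that need this prime alone. For
example, a finite structure is a retract of cosets in a $2$-group exactly when it
has a Mal'cev polymorphism and idempotent cyclic polymorphisms of all odd prime
arities.

\subsection{Blocks of Unequal Size}
On $\{o,0,1\}$ take the equivalence relation with blocks $\{o\}$ and $\{0,1\}$,
and for $c\in\Z/2$ the relation
\[
\{(o,o,o)\}\cup\{(a,b,a+b+c): a,b\in\Z/2\}.
\]
This is not a coset structure, because the blocks differ in size. It is a retract
of one over $\Z/2\times\Z/2$. Put $\iota(o)=(0,0)$ and $\iota(a)=(1,a)$, put
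$r(0,a)=o$ and $r(1,a)=a$, and replace each relation by the subgroup that its
image generates.

\subsection{Non-Solvable Groups}
Let $\sA$ consist of all cosets in all powers of the alternating group $A_5$. By
(2)$\Rightarrow$(1), it is a retract of a coset structure over a solvable
$\{2,3,5\}$-group. In particular $\Cos(A_5)$ is a quotient of a prop of cosets in
a solvable group, although $A_5$ is not a subquotient of any solvable group.

\subsection{Partial Bijections}
Take the graphs of all partial bijections of a set with $n\geq2$ elements. They
are preserved by the Mal'cev operation that returns $z$ if $x=y$, and $x$
otherwise. A cyclic polymorphism of prime arity $p\leq n$, applied to the $p$
pairs of a $p$-cycle, would give that cycle a fixed point. With
Remark~\ref{rmk:size}, this shows that a set $\pi$ suffices exactly when it
contains every prime up to $n$.

\subsection{Non-Example: Plain Relations}
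The order on $\{0,1\}$ is not difunctional. So the prop of all relations on a set
with at least two elements is not a quotient of any relational prop of cosets.
This parallels the failure of the pushout construction for plain relations in
\cite{FZ}.

\section{Concluding remarks}\label{sec:conclusion}

We have shown that finite Mal'cev structures are the retracts of coset structures
over solvable groups, identified the primes required, and shown that the Fitting
length is unbounded.

Finiteness is used throughout. We have not proved that an inclusion of diagrams
valid in finite solvable groups is valid in \emph{infinite} Mal'cev algebras. That
statement would make the equational theory of Mal'cev relations decidable, and we
leave it open. Our groups are also very large. It would be useful to know how
small they can be, and to characterise by identities the structures that need a
given Fitting length.

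\appendix

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

Assume (3). Let $\bA$ be the algebra on $A$ whose operations are a Mal'cev
polymorphism $m$ and an idempotent $\Gamma$-symmetric polymorphism for each simple
$\pi'$-group $\Gamma$. All its terms are idempotent and preserve the relations of
$\sA$. A {\bf section} of $\bA$ is a quotient of a subalgebra. Call a group
{\bf admissible} if it is a solvable $\pi$-group. Admissible groups are closed
under subgroups, quotients and extensions.

We use the following facts about algebras with a Mal'cev term
\cite[Chapters 4 and 5]{FM}.
\begin{itemize}
\item[(C1)] Congruences permute.
\item[(C2)] The commutator of congruences is monotone, distributes over joins in
each argument, and satisfies $[\alpha,\beta]\leq\alpha\wedge\beta$. For
$\theta\leq\alpha$, the congruence $\alpha/\theta$ is abelian if and only if
$[\alpha,\alpha]\leq\theta$.
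\item[(C3)] Each block of an abelian congruence is an abelian group, with any
chosen element as zero, in which $m(x,y,z)=x-y+z$. Every term restricts to an
affine map from a product of blocks to a block.
\end{itemize}
The symmetric operations are needed only for the next lemma.

\begin{lem}\label{lem:pi}
\textup{(a)} A $\pi'$-group acting by automorphisms on a section has a fixed point.
\textup{(b)} The blocks of an abelian congruence on a section are $\pi$-groups.
\end{lem}
\begin{proof}
(a) We may assume that the group $\Gamma$ is nontrivial; let $N$ be a maximal
normal subgroup. By induction on the order, the fixed points of $N$ form a nonempty
subalgebra, on which the simple group $\Delta=\Gamma/N$ acts. If $y$ lies in it and
$f$ is $\Delta$-symmetric, then $f((\delta y)_{\delta\in\Delta})$ is fixed.

(b) By idempotence a block is a subalgebra, and by (C3) its translations are
automorphisms. A translation of prime order outside $\pi$ would contradict (a).
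\end{proof}

\subsection{Regular schemes}
A function on the words over a finite alphabet is {\bf regular} if its value is
determined by the state that a finite automaton reaches. Equivalently, it factors
through a morphism to a finite monoid. A self-map $T$ of a poset is
{\bf decreasing} if $T(q)\leq q$ for all $q$. An automaton is decreasing if its
states form a poset on which every letter acts by a decreasing map. Products of
decreasing automata are decreasing.

\begin{defn}
A {\bf scheme} is a sequence $t=(t_l)_{l\geq1}$ of terms $t_l(x_1,\dots,x_l)$. For
a nonempty word $w=w_1\cdots w_l$ over a section, or over variables, put
$t(w)=t_l(w_1,\dots,w_l)$. The scheme is {\bf regular} if $w\mapsto t(w)$ is regular
on $A^+$. It is {\bf reversible} on a section $C$ if there are a $\pi$-number $n>1$
and a morphism $\eta$ from $C^*$ to an admissible group such that
\[
t(u)=t(v)\quad\text{whenever }\eta(u)=\eta(v)
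\text{ and }|u|=|v|=1 \text{ modulo } n.
\]
\end{defn}

A regular scheme is regular on every section, as one sees by lifting letters to $A$.

\begin{prop}\label{prop:scheme}
There is a regular scheme that is reversible on $\bA$.
\end{prop}

\begin{proof}[Proof that (3) implies (1), given Proposition~\ref{prop:scheme}]
Take $t$, $n$ and $\eta$ for $\bA$. Adding a factor $\Z/n$, we may assume that
$\eta(w)$ determines $|w|$ modulo $n$. The image of $\eta$ is a group, being a
finite submonoid of one. Let $K$ and $X$ be the images of the words of length $0$
and $1$ modulo $n$. Then $K$ is an admissible group and $X$ is a coset of it.
Define $r\colon X\to A$ by $r(\eta(w))=t(w)$, and let $\iota$ be $\eta$ on letters.
By idempotence, $r\iota=\mathit{id}$.

Let $R\subseteq A^k$ be a nonempty relation of $\sA$. The products of tuples from
$\iota(R)$ form a group. Those with $1$ factor modulo $n$ form a coset
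$\widehat R\subseteq X^k$ of a subgroup of $K^k$, and
$\iota(R)\subseteq\widehat R$. Applying $r$ to a product of $l$ tuples gives the
result of applying $t_l$ to $l$ tuples of $R$. Hence $r(\widehat R)\subseteq R$.
Finally, identify $X$ with $K$ by a translation, which sends cosets to cosets.
\end{proof}

We shall build schemes with nested loops over the positions of a word. That such
loops preserve regularity is familiar from \cite{Boj}. We need a small refinement.

\begin{lem}[Loops]\label{lem:loop}
Let $X$ and $Q$ be finite sets, with a map $T_c\colon Q\to Q$ for each $c\in X^L$.
For a word $w$, let $T(w)$ be the result of applying the maps
$T_{(w_{i_1},\dots,w_{i_L})}$ in turn, for all tuples $(i_1,\dots,i_L)$ of
positions in lexicographic order. Then $w\mapsto T(w)$ is regular. If $Q$ is a
poset and every $T_c$ is decreasing, it is computed by a decreasing automaton.
\end{lem}
\begin{proof}
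For $L=1$, take the states to be the maps $Q\to Q$, start at the identity, and let
$x$ send $f$ to $T_x\circ f$. In the ordered case this is decreasing for the
pointwise order.

For $L>1$, let $T^x(w)$ be the loop with its first entry fixed at $x\in X$. By
induction an automaton computes the table $(T^x(w))_{x\in X}$. We have
$T(w)=T^{w_l}(w)\circ\dots\circ T^{w_1}(w)$. There are finitely many possible
tables, and in the ordered case they consist of decreasing maps. Run the automaton
of the case $L=1$ for each of them, in parallel with the automaton for the table.
\end{proof}

\subsection{The induction}
List the finitely many sections of $\bA$, up to isomorphism, in order of size. The
scheme $t_l=x_1$ is regular, and reversible on the one-element algebra. Suppose
that $t$ is regular and is reversible on an initial segment $\cK$ of the list, and
let $B$ be the next section. We shall find a regular scheme that agrees with $t$ on
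$\cK$ and is reversible on $B$. This proves Proposition~\ref{prop:scheme}.

Every section smaller than $B$ is isomorphic to a member of $\cK$. If $B$ has two
minimal nonzero congruences, it embeds in a product of two smaller sections, and
$t$ is already reversible on $B$. So assume that $B$ has a least nonzero
congruence $\mu$.

Choose morphisms $\eta_C$ for $C\in\cK$ and a common modulus $n$ that witness
reversibility. Call a word {\bf good} if its length is $1$ modulo $n$. For words
$u,v$ over any finite alphabet $X$, write $u\equiv v$ if
\begin{itemize}
\item each letter occurs equally often in $u$ and $v$, modulo $n$, and
\item $\eta_C(f(u))=\eta_C(f(v))$ for every $C\in\cK$ and every map $f\colon X\to C$.
\end{itemize}
This is a monoid congruence, and $X^*/{\equiv}$ is an admissible group. The
relation is preserved by maps of alphabets, and does not change when the alphabet
is enlarged. Put $G_0=B^*/{\equiv}$, and write $[w]$ for the class of $w$. For good
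words $u\equiv v$ we have
\begin{equation}\tag{$*$}\label{eq:star}
\begin{aligned}
t(u)&=t(v) &&\text{over a member of $\cK$, or a proper subalgebra of $B$;}\\
t(u)&\mathrel{\mu}t(v) &&\text{over $B$.}
\end{aligned}
\end{equation}
Finally, put $L=|B|$.

\subsection{The abelian case}
Suppose that $\mu$ is abelian. Let $k$ be the least common multiple of the
exponents of its blocks. By Lemma~\ref{lem:pi}, it is a $\pi$-number. We first
explain how to turn linear combinations of words into terms.

Let $P(X)$ be the monoid of pairs $(u,v)$ of words over $X$ with $u\equiv v$. An
{\bf expression} over $X$ is built from elements of $P(X)$ by products $EE'$ and by
the ternary operation $E-E'+E''$. It has a value in the monoid ring $\Z[P(X)]$,
and every element with coefficient sum $1$ is such a value. Write
$E^1,E^2\in\Z[X^*]$ for the two projections of the value. Expressions act on
functions $\kappa$ from $P(X)$ to any algebra with an operation $m$, by
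\begin{gather*}
(p\kappa)(q)=\kappa(qp),\qquad (EE')\kappa=E(E'\kappa),\\
((E-E'+E'')\kappa)(q)=m\big((E\kappa)(q),(E'\kappa)(q),(E''\kappa)(q)\big).
\end{gather*}

Let $s$ be a regular scheme satisfying \eqref{eq:star}. Let $E=(E_l)$ be a sequence
of expressions over $\{x_1,\dots,x_l\}$ with $E_l^2=x_1\cdots x_l$, and write $E(w)$
for the result of substituting the letters of $w$. Put
\[
\kappa_y(u,v)=\begin{cases}m(s(u),s(v),y)&\text{if $u$ is good,}\\
y&\text{otherwise,}\end{cases}
\qquad\qquad s^E(w)=\big(E(w)\,\kappa_{s(w)}\big)(1,1).
\]
Read with $w=x_1\cdots x_l$ in the algebra of terms, this defines a scheme $s^E$.
The same formula then holds for words over any section.

Choose a morphism $A^*\to M_A$ to a finite monoid that determines goodness and the
values of $s$. Let $\overline P$ be the image of $P(A)$ in $M_A\times M_A$. An
expression $E$ over $A$ induces a self-map $\langle E\rangle$ of the finite set
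$A^{\overline P}$, and $\langle EE'\rangle=\langle E\rangle\langle E'\rangle$. Also
let $s_*\colon\Z[B^*]\to(\Z/k)[B]$ be the linear map that sends a good word $u$ to
the basis element $s(u)$, and other words to $0$.

\begin{lem}\label{lem:eval}
\textup{(a)} $s^E$ agrees with $s$ on $\cK$, and modulo $\mu$ on $B$. In
particular it satisfies \eqref{eq:star}.

\textup{(b)} If $w\mapsto\langle E(w)\rangle$ is regular on $A^+$, then $s^E$ is
regular.

\textup{(c)} For good $w$ over $B$, the value $s^E(w)$ depends only on $[w]$ and
$s_*(E(w)^1)$.
\end{lem}
\begin{proof}
By \eqref{eq:star}, the function $\kappa_y$ is constantly $y$ on a member of $\cK$,
and on $B$ it takes values in the block of $y$. This gives (a). Over $A$ it factors
through $\overline P$, so $s^E(w)$ is determined by $s(w)$ and
$\langle E(w)\rangle$. This gives (b).

For (c), let $y=s(w)$. Its block $U$ depends only on $[w]$. Let
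$\sum z_{u,v}(u,v)$ be the value of $E(w)$. Since $m$ is $x-y+z$ on $U$, induction
on expressions shows that $s^E(w)$ is the affine combination
$\sum z_{u,v}\kappa_y(u,v)$.

For each block $W$, the map $m\colon W\times W\times U\to U$ is affine and satisfies
$m(p,p,y')=y'$. So $m(p,q,y')=y'+\tau_W(p-q)$ for an additive map $\tau_W$ on
differences, and $\tau_U$ is the identity. Fix a point $o_W$ in each block. Then
\[
s^E(w)=y+\sum_W\tau_W\Big(\sum z_{u,v}(s(u)-o_W)-\sum z_{u,v}(s(v)-o_W)\Big),
\]
where the inner sums run over good pairs with $s(u),s(v)\in W$. As $E(w)^2=w$, the
second inner sum is $y-o_U$ if $W=U$, and zero otherwise. Hence
\[
s^E(w)=o_U+\sum_W\tau_W\Big(\sum z_{u,v}(s(u)-o_W)\Big),
\]
which depends only on $U$ and $s_*(E(w)^1)$.
\end{proof}

We apply this twice. The first application removes every non-solvable group from
the automaton for $t$ on $B$.

\begin{lem}\label{lem:tame}
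There is a regular scheme $t'$, agreeing with $t$ on $\cK$ and modulo $\mu$ on $B$,
with the following property. There are a decreasing automaton $(Q,q_0)$ and a
morphism $\vartheta$ from $B^*$ to an admissible group $G_1$, such that
$\vartheta(w)$ determines $[w]$, and $(q_0w,\vartheta(w))$ determines $t'(w)$ for
good $w$.
\end{lem}
\begin{proof}
Let $\beta\colon B^*\to M$ be a morphism onto a finite monoid that determines $[w]$
and $t(w)$. Extend it linearly to the finite ring $\Lambda=(\Z/k)[M]$. Then $t_*$
factors through $\beta$. Choose $N\geq1$ such that $a^N$ is idempotent for all
$a\in\Lambda$.

For nonempty $Y\subseteq B$, let $\Lambda_Y$ be the span of $\beta(Y^*)$, and let
$J_Y$ be the kernel of $\Lambda_Y\to(\Z/k)[G_0]$. This ideal is spanned by the
differences $\beta(u)-\beta(v)$ with $u\equiv v$ over $Y$. The set $1+J_Y$ is a
finite multiplicative monoid. Let $I_Y$ be its minimal ideal.

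\emph{A generic element of the minimal ideal.} For $c\in B^L$ with set of entries
$Y$, write some element of $I_Y$ as $1+\sum_i a_i(\beta(u_i)-\beta(v_i))$, with
$a_i\in\Z$ and $u_i\equiv v_i$ over $Y$. Take variables $z_1,\dots,z_L$, and replace
each letter $b\in Y$ by one fixed $z_h$ with $c_h=b$. This gives words
$u_i'\equiv v_i'$. Let $H_c$ be an expression with value
\[
(1,1)+\sum_i a_i\big((u_i',v_i')-(v_i',v_i')\big),
\]
and let $H$ be the product of all the $H_c$. Then $H^2=1$, where the superscript
denotes the second projection. Substitute for the variables a tuple $c$ with set of
entries $Y$. The first projection of every factor is sent by $\beta$ into $1+J_Y$,
and that of $H_c$ into $I_Y$. Hence $\beta(H(c)^1)\in I_Y$.

\emph{The scheme.} Start with $D=(1,1)$. For each tuple
$c=(x_{i_1},\dots,x_{i_L})$, in lexicographic order, replace $D$ by the product of
$N$ copies of $D\,H(c)\,D$. Call the result $D_l$, and put
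\[
E_l=D_l\,(x_1,x_1)\,D_l\,(x_2,x_2)\cdots(x_l,x_l)\,D_l .
\]
Its second projection is $x_1\cdots x_l$. Let $t'=t^E$. By Lemma~\ref{lem:loop},
$\langle D(w)\rangle$ is a regular function of $w\in A^+$. For each of its finitely
many values, $\langle E(w)\rangle$ is a product of factors that depend on single
letters. So $t'$ is regular, by Lemma~\ref{lem:eval}(b).

\emph{Its value on $B$.} Order the idempotents of $\Lambda$ by $e'\leq e$ if
$e'=ee'e$. The element $e(w)=\beta(D(w)^1)$ is obtained from $1$ by a loop of the
decreasing maps $e\mapsto(e\,\beta(H(c)^1)\,e)^N$. By Lemma~\ref{lem:loop}, a
decreasing automaton computes $e(w)$. Another computes the set $Y$ of letters of
$w$. Let $(Q,q_0)$ be their product. The loop stays in $1+J_Y$ and meets a tuple
whose set of entries is $Y$, so $e(w)\in I_Y$.

Now let $e\in I_Y$ be any idempotent. The corner of a finite monoid at an idempotent
of its minimal ideal is a group, so $e+eJ_Ye$ is a group. The ideal $eJ_Ye$ of the
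finite ring $e\Lambda_Ye$ therefore lies in the Jacobson radical, and is nilpotent.
Thus $e+eJ_Ye$ is a nilpotent $\pi$-group. Let $G_{e,Y}$ be the submonoid of
$e\Lambda_Ye$ generated by the elements $e\beta(b)e$ for $b\in Y$. It maps to $G_0$,
and the preimage of $1$ lies in $e+eJ_Ye$. So each of its elements has an invertible
power, and $G_{e,Y}$ is an admissible group.

Let $G_1=G_0\times\prod_{e,Y}G_{e,Y}$. Let $\vartheta(b)$ have components $[b]$ and
$e\beta(b)e$, taking the identity in $G_{e,Y}$ when $b\notin Y$. For $e=e(w)$ we have
\[
\beta(E(w)^1)=\prod_i e\beta(w_i)e,
\]
which is determined by $q_0w$ and $\vartheta(w)$. Apply Lemma~\ref{lem:eval}(c).
\end{proof}

The second application replaces the decreasing automaton by a unipotent group. It
uses the triangular representation of such automata, as in \cite{AMSV}.

\begin{lem}
There is a regular scheme that agrees with $t$ on $\cK$ and is reversible on $B$.
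\end{lem}
\begin{proof}
Let $N$ now be the exponent of $G_1$. Then $x^N\equiv1$ for a single letter $x$, so
we may form the expressions
\[
F(x)=(1,1)-(x^N,1)+(x^{N+1},x),\qquad F_l=F(x_1)\cdots F(x_l).
\]
The second projection of $F(x)$ is $x$, and $w\mapsto\langle F(w)\rangle$ is a
monoid morphism. By Lemma~\ref{lem:eval}, $t''=(t')^F$ is regular and agrees with
$t$ on $\cK$.

Let $V=(\Z/k)[Q\times G_1]$, with letters acting on the right by
$(q,g)b=(qb,g\vartheta(b))$. By Lemma~\ref{lem:tame}, $t'_*(z)$ depends only on
$(q_0,1)z$. Let $\rho(b)$ be the operator $1-b^N+b^{N+1}$ on $V$. By
Lemma~\ref{lem:eval}(c), for good $w$ the value $t''(w)$ depends only on $[w]$ and
$\rho(w_1)\cdots\rho(w_l)$. We have
\[
(q,g)\rho(b)=\begin{cases}(q,g\vartheta(b))&\text{if }qb=q,\\
(q,g)+\text{terms with states below $q$}&\text{if }qb<q.\end{cases}
\]
So the $\rho(b)$ are block triangular, and their diagonal blocks are translations of
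$G_1$. They generate a group, which is an extension of a subgroup of $G_1^Q$ by a
group of unitriangular matrices over $\Z/k$. This group is admissible, so $t''$ is
reversible on $B$.
\end{proof}

\subsection{The nonabelian case}
Suppose that $\mu$ is not abelian. We begin with an interpolation lemma of a
classical kind; compare \cite{MR}.

\begin{lem}\label{lem:interpolate}
Let $f\colon B^h\to B$ commute with all automorphisms of $B$. Suppose that
$f(b)\mathrel{\mu}b_1$ for all $b$, and that $f(b)=b_1$ whenever the entries of $b$
do not generate $B$. Then some term induces $f$ on $B$, and the first projection on
every member of $\cK$.
\end{lem}
\begin{proof}
Let $\mathbf F$ be the finite algebra of $h$-ary terms, modulo the identities of
$\cK\cup\{B\}$. For an $h$-tuple $c$ in one of these algebras, let $\theta_c$ be the
kernel of evaluation at $c$. Let $b$ generate $B$. Then $\mathbf F/\theta_b\cong B$,
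so there is a least congruence $\theta_b^+$ strictly above $\theta_b$, and
$[\theta_b^+,\theta_b^+]\not\leq\theta_b$. If $\alpha,\alpha'\not\leq\theta_b$, then
(C2) gives
\[
[\theta_b^+,\theta_b^+]\leq[\alpha\vee\theta_b,\alpha'\vee\theta_b]
\leq(\alpha\wedge\alpha')\vee\theta_b ,
\]
and hence $\alpha\wedge\alpha'\not\leq\theta_b$.

If $\theta_c\leq\theta_b$, then the subalgebra generated by $c$ maps onto $B$, with
$c\mapsto b$. Members of $\cK$ have size at most $|B|$ and are not isomorphic to
$B$. So $c$ is a tuple in $B$, in the $\Aut(B)$-orbit of $b$.

Let $\delta$ be the meet of $\theta_b^+$ with the $\theta_c$ for all tuples $c$
outside that orbit. It follows that $\delta\not\leq\theta_b$, so
$\theta_b^+=\delta\vee\theta_b=\delta\,;\theta_b$ by (C1). We can therefore change
the value of any term at $b$ to any element of the same $\mu$-block, without changing
its values outside the orbit of $b$. Start with $x_1$, and correct one orbit at a
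time.
\end{proof}

Next we prescribe the values that the new scheme should take on $B$. We use the
extension of $G_0$ by flows on its Cayley graph, which is a standard tool in the
theory of profinite graphs \cite{AS}. Let $d$ be the largest $\pi$-number dividing
$|\Aut(B)|$. The Cayley graph has an edge $(g,b)$ from $g$ to $g[b]$ for each
$g\in G_0$ and $b\in B$. Let $z(w)\in(\Z/d)[G_0\times B]$ count how often the path
of $w$, starting at $1$, uses each edge. Then
\[
\eta(w)=(z(w),[w])\in(\Z/d)[G_0\times B]\rtimes G_0
\]
is a morphism. Its image $G$ is admissible, and $\Aut(B)$ acts on $G$ with
$\gamma\eta(w)=\eta(\gamma w)$. Let $G^{\mathrm{good}}$ be the image of the good
words.

\begin{lem}\label{lem:output}
There is an $\Aut(B)$-equivariant map $h\colon G^{\mathrm{good}}\to B$ such that
$h(\eta(w))\mathrel{\mu}t(w)$ for all good $w$, with equality if the letters of $w$
do not generate $B$.
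\end{lem}
\begin{proof}
Call a good word $w$ \emph{small} if $w\equiv u$ for some word $u$ over a proper
subalgebra. In that case put $h(\eta(w))=t(u)$.

To see that this is well defined, let $u\equiv v$ be good words over proper
subalgebras $C$ and $C'$. Some letter $o$ occurs in $u$ a nonzero number of times
modulo $n$, so it occurs in $v$ too. Let $f\colon B\to C$ fix $C$ and send every
other element to $o$. Then $v\equiv u=f(u)\equiv f(v)$, and $f(v)$ is a word over
$C\cap C'$. By \eqref{eq:star}, $t(u)=t(f(v))=t(v)$. So far $h$ is equivariant and
has the required values.

Now let $w$ be good and not small, and let $\Gamma$ be the stabiliser of $\eta(w)$ in
$\Aut(B)$. We claim that $\Gamma$ is a $\pi'$-group. Otherwise it contains an element
$\gamma$ of prime order $p\in\pi$, and $p$ divides $d$. The letters fixed by $\gamma$
form a proper subalgebra, or there are none. Let $Z\leq G_0$ be the subgroup generated
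by their classes. Since $w$ is not small, $[w]\notin Z$. The path of $w$ therefore
leaves $Z$ once more often than it enters.

An edge that leaves or enters $Z$ has a label not fixed by $\gamma$. As $\gamma$
preserves $Z$, it permutes the leaving edges in orbits of size $p$, and likewise the
entering edges. But $z(w)$ is $\gamma$-invariant. So the path leaves $Z$, and also
enters it, a multiple of $p$ times. This contradiction proves the claim.

For $\gamma\in\Gamma$ we have $\gamma w\equiv w$, so
$\gamma t(w)=t(\gamma w)\mathrel{\mu}t(w)$. Automorphisms preserve $\mu$, so $\Gamma$
acts on the block of $t(w)$. By Lemma~\ref{lem:pi}(a), it fixes a point there. Take
this point as $h(\eta(w))$ for one representative of each orbit, and extend
equivariantly.
\end{proof}

\begin{lem}
There is a regular scheme $t'$ that agrees with $t$ on $\cK$ and satisfies
$t'(w)=h(\eta(w))$ for all good words $w$ over $B$. In particular it is reversible on
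$B$.
\end{lem}
\begin{proof}
Choose a representative for each $\Aut(B)$-orbit of generating tuples in $B^L$. For a
generating tuple $c$, let $\gamma_c$ be the unique automorphism that takes $c$ to its
representative. Define operations $O_g$, for $g\in G$, and $S$ on $B$ by
\begin{align*}
O_g(y,c)&=\gamma_c^{-1}h(g)
&&\text{if $c$ generates, $g\in G^{\mathrm{good}}$ and }
\gamma_c^{-1}h(g)\mathrel{\mu}y,\\
S\big(y,c,x,(y_b)_{b\in B}\big)&=y_{\gamma_cx}
&&\text{if $c$ generates and }y_{\gamma_cx}\mathrel{\mu}y,
\end{align*}
with value $y$ in all other cases. They commute with automorphisms, because
$\gamma_{\gamma c}=\gamma_c\gamma^{-1}$. By Lemma~\ref{lem:interpolate} they are
induced by terms that return $y$ on every member of $\cK$. Using these terms, define
by recursion on a word of variables
\[
P_g(y,c;1)=O_g(y,c),\qquad
P_g(y,c;xw)=S\big(y,c,x,(P_{g\eta(b)}(y,c;w))_{b\in B}\big).
\]
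On $\cK$ these terms return $y$. They also return $y$ on $B$ if $c$ does not generate.
If $c$ generates $B$, induction on $w$ gives
$P_g(y,c;w)=O_{g\eta(\gamma_cw)}(y,c)$. Hence, by equivariance of $h$,
\[
P_1(y,c;w)=h(\eta(w))\qquad
\text{if $c$ generates, $w$ is good and }y\mathrel{\mu}t(w).
\]

Define $t'_l$ as follows. Start with $y=t_l(x_1,\dots,x_l)$. For each tuple
$c=(x_{i_1},\dots,x_{i_L})$, in lexicographic order, replace $y$ by
$P_1(y,c;x_1\cdots x_l)$. Then $t'=t$ on $\cK$. Let $w$ be a good word over $B$. If its
letters do not generate $B$, then $t'(w)=t(w)=h(\eta(w))$. If they do, some tuple $c$
in the loop generates $B$, and from that step on the value is $h(\eta(w))$.

It remains to check regularity on $A$. The finite table $(P_g(y,c;w))_{g,y,c}$, with
$g\in G$, $y\in A$ and $c\in A^L$, determines together with $x$ the table of $xw$. So
it is a regular function of $w$. For each of its finitely many values, the loop is
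regular by Lemma~\ref{lem:loop}. Since $t$ is regular, so is $t'$.
\end{proof}

This completes the induction, and with it the proofs of
Proposition~\ref{prop:scheme} and Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem~\ref{thm:fitting}}\label{app:fitting}

Let $\Hp(G)$ be the set of operations on $G$ defined by heap words, and $\Clo(\bA)$
the set of term operations of $\bA$. A {\bf minion map} between such sets preserves
arities and commutes with all substitutions of variables for variables. If its target
consists of idempotent operations, it sends projections to projections.

Let $\bA=(A;m)$ be a finite Mal'cev algebra and $p$ a prime. Define $\bA^{(p)}$ on the
set $\{o\}\cup\big((\Z/p\setminus\{0\})\times A\big)$, with $\deg o=0$ and
$\deg(i,a)=i$. The element $m(x,y,z)$ has degree $\deg x-\deg y+\deg z$. When this is
nonzero, its second coordinate is
\begin{itemize}
\item $m$ applied to the three second coordinates, if no argument is $o$;
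\item the second coordinate of the first argument other than $o$, otherwise.
\end{itemize}
This operation satisfies \eqref{eq:malcev}. Suppose that a term is evaluated at
$(1,a_1),\dots,(1,a_l),o$. By induction on the term, the degree of the result does not
depend on the $a_i$. If it is nonzero, the second coordinate is a term operation of
$\bA$ in $a_1,\dots,a_l$.

\begin{lem}\label{lem:descend}
Let $G$ be a finite group, and let $K$ be the subgroup generated by its elements of
$p$-power order. If there is a minion map $\xi\colon\Hp(G)\to\Clo(\bA^{(p)})$, then
there is a minion map $\Hp(K)\to\Clo(\bA)$.
\end{lem}
\begin{proof}
For $i\geq0$, let $\theta_i(x,z)=(xz^{-1})^iz$. On degrees, $\xi(\theta_i)$ acts as an
affine map; let $f(i)\in\Z/p$ be its coefficient of $x$. Then $f(0)=0$. The image of
$(xz^{-1})^iy$ acts on degrees as some $\alpha x+\beta y+\gamma z$. The substitutions
$y=z$, $x=z$ and $y=x$ give $\alpha=f(i)$, $\beta=1$ and $\alpha+\beta=f(i+1)$. Hence
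$f(i)=i$ modulo $p$.

Choose $\varepsilon\geq1$, congruent to $1$ modulo $p$, such that $g^\varepsilon$ is
the $p$-part of $g$ for every $g\in G$. For $s\in\Hp(K)$, put
\[
s^\sharp(x_1,\dots,x_l,z)=
s\big((x_1z^{-1})^\varepsilon,\dots,(x_lz^{-1})^\varepsilon\big)\,z .
\]
The arguments of $s$ lie in $K$, so this is well defined. Heap words commute with
right translation, so $s^\sharp\in\Hp(G)$. Identifying all the $x_i$ in $s^\sharp$
gives $\theta_\varepsilon$. Therefore
$\xi(s^\sharp)((1,a_1),\dots,(1,a_l),o)$ has degree $f(\varepsilon)=1$. Its second
coordinate is a term operation $\xi'(s)$ of $\bA$, and $\xi'$ commutes with
substitution of variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fitting}]
Let $\bA_0=(\Z/2;\,x+y+z)$ and $\bA_i=\bA_{i-1}^{(p_i)}$, where $p_1,p_2,\dots$
alternate between $2$ and $3$. The term operations of a finite Mal'cev algebra are the
polymorphisms of some structure with finitely many relations \cite{AMM}. Let $\sA$ be
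such a structure for $\bA_j$, and suppose that it is a retract of a coset structure
over a finite solvable group $G$. Then $f\mapsto r\circ f\circ\iota$ is a minion map
$\Hp(G)\to\Clo(\bA_j)$.

Put $K_0=G$, and let $K_{i+1}$ be generated by the elements of $K_i$ whose order is a
power of $p_{j-i}$. Applying Lemma~\ref{lem:descend} $j$ times gives a minion map
$\Hp(K_j)\to\Clo(\bA_0)$. The two binary projections of $\bA_0$ are distinct, so
$K_j\neq1$.

Write $D(K)$ for the least normal subgroup of $K$ with nilpotent quotient. For
$1\leq i<j$, the group $K_i/D(K_i)$ is nilpotent and is generated by elements whose
orders are powers of a single prime. So its order is a power of that prime. Since the
primes alternate, $K_{i+1}\leq D(K_i)$. Thus $1\neq K_j\leq D^{j-1}(G)$, and $G$ has
Fitting length at least $j$.
\end{proof}

\end{document}
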